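\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem*{GT}{Green--Tao Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title[Nilsequences and the Hilbert Transform]
{Wiener--Wintner for the Hilbert Transform with Nilsequence Weights}
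\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be an invertible measure preserving transformation of a probability space, and let $f\in L^p$, $p>1$. We show that for almost every $\omega$,
\[
\lim_{N\to\infty}\sum_{0<|n|\le N}\frac{w(n)f(T^n\omega)}{n}
\qquad\text{exists for all H\"older nilsequences $w$.}
\]
Behind this are oscillation, jump and variation inequalities for the sharply truncated Hilbert transform, on $\Z$ and on $\R$, with the supremum over nilsequences inside the norm. They contain the polynomial Carleson theorem on the integers.
\end{abstract}

\maketitle

\section{The Main Theorem}

This paper measures the convergence of the truncated Hilbert transform of a function multiplied by a weight, where the weight may be chosen separately at each point. Lacey and Terwilleger \cite{LT} did this for the weights $e^{i\theta y}$ on the real line. Our weights are nilsequences, and we work on the integers as well.

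Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. Let $G=G_0=G_1\supset\dots\supset G_{d+1}=\{1\}$ be closed connected rational subgroups with $[G_i,G_j]\subset G_{i+j}$. Fix a Riemannian metric on $X=G/\Gamma$ and an exponent $0<\alpha\le1$. Let $\cW$ be the set of all functions
\[
w(y)=F(g(y)\Gamma),\qquad g(y)=\exp\sum_{j=0}^d y^ja_j,\quad a_j\in\log G_j,\quad \|F\|_{C^\alpha(X)}\le1 .
\]
This set is invariant under translations and dilations of $y$. A constant multiple of such a $w$, for any $X$ and $\alpha$, is a \emph{H\"older nilsequence}. The case $G=G_d=\R$ gives the phases $e^{iP(y)}$, with $P$ any real polynomial of degree at most $d$.

On $\Z$ and on $\R$ respectively, the truncations are defined by
\[
H_tf(x)=\sum_{0<|n|\le t}\frac{f(x+n)}n,\qquad
H_{t'}f(x)-H_tf(x)=\int_{t<|y|\le t'}f(x+y)\,\frac{dy}y ,
\]
with $H_1f=0$ in the second case. We write $Hf(x)$ for the function $t\mapsto H_tf(x)$. For a function $a$ on $(0,\infty)$ and an increasing sequence $\mathbf t=(t_j)$, put
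\[
\Osc_{\mathbf t}(a)^2=\sum_j\ \sup_{t_j\le t<t'<t_{j+1}}|a(t')-a(t)|^2 .
\]
Consider also the increments $a(t')-a(t)$ over finite families of non-overlapping intervals $[t,t']$. Let $V^\rho(a)$ be the supremum of their $\ell^\rho$ norms, and let $N_\lambda(a)$ be the supremum of the number of them that exceed $\lambda$ in modulus.

\begin{theorem}\label{t.main}
Let $1<p<\infty$ and $\rho>2$. Both on $\Z$ and on $\R$,
\begin{align}
\Bigl\|\sup_{w\in\cW}\Osc_{\mathbf t}\bigl(H(wf)\bigr)\Bigr\|_p&\le C\|f\|_p,\label{e.osc}\\
\Bigl\|\sup_{w\in\cW}\lambda\,N_\lambda\bigl(H(wf)\bigr)^{1/2}\Bigr\|_p&\le C\|f\|_p,\label{e.jump}\\
\Bigl\|\sup_{w\in\cW}V^\rho\bigl(H(wf)\bigr)\Bigr\|_p&\le C_\rho\|f\|_p.\label{e.var}
\end{align}
The constants depend on the filtered nilmanifold $X$, on $\alpha$ and on $p$, but not on $\mathbf t$ or $\lambda>0$.
\end{theorem}

The main theorem of \cite{LT} is \eqref{e.osc} on $\R$ for linear phases, with a smooth even cutoff $\zeta(y/t)$, with $t$ restricted to powers of $2^{1/n}$, and with a constant depending on $n$. Since $\zeta(y/t)=-\int_0^\infty\zeta'(u)\one_{|y|\le ut}\,du$, it follows from \eqref{e.osc} with a constant independent of $n$. The conjecture on sharp cutoffs at the end of \cite{LT} follows too, with the supremum over modulations included. On $\Z$, \eqref{e.var} contains the polynomial Carleson inequality
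\begin{equation}\label{e.poly}
\Bigl\|\sup_{\deg P\le d}\ \sup_{N}\Bigl|\sum_{0<|n|\le N}f(x+n)\frac{e^{iP(n)}}n\Bigr|\Bigr\|_{\ell^p}\le C_{d,p}\|f\|_{\ell^p},\qquad 1<p<\infty .
\end{equation}
The ergodic consequence is the following.

\begin{corollary}\label{c.ww}
Let $T$ be an invertible measure preserving transformation of a probability space $(\Omega,\mu)$, and let $f\in L\log L\log\log\log L(\mu)$. There is a set of full measure on which
\[
\lim_{N\to\infty}\sum_{0<|n|\le N}\frac{w(n)f(T^n\omega)}n
\qquad\text{exists for all H\"older nilsequences $w$.}
\]
For a measure preserving flow and $f\in L^p(\mu)$, $p>1$, the same is true of $\lim_{s\downarrow0}\int_{s<|t|<1/s}w(t)f(T_t\omega)\,dt/t$.
\end{corollary}

For ordinary ergodic averages, the Wiener--Wintner theorem was extended to polynomial phases by Lesigne \cite{Les} and to nilsequences by Host and Kra \cite{HK}. Lacey's survey \cite{Lac} raises the problem of a Hilbert transform version of Lesigne's theorem. Zorin-Kranich \cite{ZK} suggests a Carleson theorem with modulation by nilsequences.

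After \cite{LT}, variational estimates for linear phases were obtained by Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW}. The analogue of \eqref{e.poly} on $\R$ is due to Lie \cite{Lie}. The closest earlier work is that of Becker, Jamneshan and Thiele \cite{BJT}. They prove \eqref{e.var} for polynomial phases on $\R$, and indeed for general kernels on homogeneous Lie groups, and they record the case $d=2$ of \eqref{e.poly} as open. On $\Z$, phases \emph{without a linear term} were treated by Krause and Roos \cite{KR} and Krause \cite{K1,K2}. As far as we know, Theorem~\ref{t.main} is new on $\Z$ for every $d\ge2$, and on $\R$ for nonabelian $G$. The endpoint inequalities \eqref{e.osc} and \eqref{e.jump} appear to be new for polynomial phases on $\R$ as well.

The proof does not use Carleson's theorem, but it follows the plan of the original arguments of Carleson \cite{Car} and Hunt \cite{Hunt}. At each level of accuracy an arbitrary weight is replaced by one from a short list, and an exponential estimate pays for the length of the list. The new step is the construction of the list, in Proposition~\ref{p.main}. It uses the equidistribution theorem of Green and Tao \cite{GT}, and the principle, familiar from \cite{GTZ}, that correlating nilsequences differ by something of lower order.

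\section{Deduction of Theorem~\ref{t.main}}

We work on $\Z$ unless stated otherwise. For $s\ge0$, $J_s(x)$ is the dyadic interval of length $2^s$ containing $x$, and $3J$ is the union of $J$ and its two neighbours. We write $\cM$ for the uncentered maximal function, and $\cM_qf=(\cM|f|^q)^{1/q}$. We often use that $V^2\le(V^1V^\infty)^{1/2}$.

We take as known the unweighted case $w=1$ of \eqref{e.osc}--\eqref{e.var} on $\Z$, for all $1<p<\infty$; see \cite{CJRW,Slo,MSZ}. We also use the jump inequality $\|\lambda N_\lambda^{1/2}\|_2\lesssim\|f\|_2$ for the one-sided averages of $f$ \cite{JKRW}.

Call a seminorm $\cN$ on functions of $t$ \emph{admissible} if
\begin{enumerate}
\item[(N1)] $\cN\le V^2$;
\item[(N2)] $\cN(a)$ does not increase when $a(t)$ is replaced by $a(\min(\max(t,t_1),t_2))$, $t_1\le t_2$;
\item[(N3)] $\|\cN(Hv)\|_r\le A_r\|v\|_r$ for $1<r<2$.
\end{enumerate}
Thus $\Osc_{\mathbf t}$ and $V^\rho$ are admissible. To handle jumps, in the spirit of \cite{PX}, let $U_m(a)$ be $m^{-1/2}$ times the supremum of the sums of the moduli of at most $m$ non-overlapping increments. It satisfies (N1) and (N2). For $\beta>0$ and $1<r<2$,
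\[
U_m\le m^{-1/2}\int_0^\infty\min(m,N_\lambda)\,d\lambda
\le\beta+m^{(1-r)/2}\int_{\beta m^{-1/2}}^\infty N_\lambda^{r/2}\,d\lambda .
\]
When this is applied to $Hv$, the last term has $\ell^1$ norm $\lesssim\beta^{1-r}\|v\|_r^r$. This gives weak type $(r,r)$, and by interpolation $U_m$ satisfies (N3), uniformly in $m$.

Fix an admissible $\cN$ and put $\cC f=\sup_{w\in\cW}\cN(H(wf))$. Let $\cC_Sf$ be the same with $t$ replaced by $\min(t,2^S)$. Constants below depend on $\cN$ only through the $A_r$. Everything will follow from a local estimate, which is proved in the next section.

\begin{proposition}\label{p.local}
Let $I_0$ be a dyadic interval of length $2^S$, let $M\ge2$, and let $|f|\le M$. Outside a subset of $I_0$ of cardinality at most $|I_0|/M$,
\[
\cC_Sf\le C(\log M)\,(\cM f+M^{-1})\qquad\text{on }I_0 .
\]
\end{proposition}

We also need a standard regularity estimate.

\begin{lemma}\label{l.reg}
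If $x,x'\in J$, $v$ vanishes on $3J$, and $q>1$, then
\[
V^2\bigl(Hv(x)-Hv(x')\bigr)\lesssim_q\cM_qv(x').
\]
\end{lemma}

\begin{proof}
The difference vanishes for $t\le|J|$. Consider a block $2^{s-1}\le t\le2^s$ with $2^s>|J|$. The $V^1$ norm there is $\lesssim\cM v(x')$. An increment in the block is the sum of $v$ against a kernel supported within $2^{s+1}$ of $x'$. This kernel is $O(2^{-s})$ at $4|J|$ points at most, and $O(|J|4^{-s})$ elsewhere. By H\"older's inequality the $V^\infty$ norm on the block is $\lesssim(|J|2^{-s})^{1/q'}\cM_qv(x')$. Hence the $V^2$ norms of the blocks are dominated by a geometric series.
\end{proof}

\subsection*{The theorem on $\Z$}
Let $1<q_0<q<p$. We claim that if $f$ is supported in $3J$, with $J$ dyadic, and $\sum|f|^q\le|J|$, then
\begin{equation}\label{e.L1}
\sum_{x\in J}\cC f(x)\lesssim|J| .
\end{equation}
Let $f_0=f\one_{|f|\le1}$ and $f_j=f\one_{2^{j-1}<|f|\le2^j}$ for $j\ge1$, and set
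\[
Y=\sum_{j\ge0}(j+1)(\cM f_j+2^{-j})\lesssim1+\cM(|f|^{q_0}).
\]
For $m\ge2$, apply Proposition~\ref{p.local} to $f_j$ on the parent of $J$, with $M=2^{j+1}m$. We find that $\cC f\le CY\log m$ on $J$, except at $2|J|/m$ points at most. So $\cC f/Y$ has exponential tails on $J$, while the average of $Y^{q/q_0}$ over $J$ is bounded. H\"older's inequality gives \eqref{e.L1}.

Now let $f$ be finitely supported, so that $\cC f(x)=O(1/|x|)$ at infinity. For $x,x'\in J$, Lemma~\ref{l.reg} gives
\[
|\cC f(x)-\cC(f\one_{\Z\setminus3J})(x')|\le\cC(f\one_{3J})(x)+C\cM_qf(x').
\]
By \eqref{e.L1}, the dyadic sharp function of $\cC f$ is $\lesssim\cM_qf$. The Fefferman--Stein inequality yields $\|\cC f\|_p\lesssim\|f\|_p$. This proves \eqref{e.osc} and \eqref{e.var}, for general $f$ by Fatou's lemma.

If $\lambda N_\lambda^{1/2}>\beta$, then $U_m>\beta$ for $m=\lfloor\beta^2/\lambda^2\rfloor+1$. Split $f$ at height $\beta$, and use the bounds for $\cC$ with $\cN=U_m$ at exponents $1<p_0<p<p_1$. The set where the supremum in \eqref{e.jump} exceeds $\beta$ has cardinality
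\[
\lesssim\beta^{-p_0}\|f\one_{|f|>\beta}\|_{p_0}^{p_0}+\beta^{-p_1}\|f\one_{|f|\le\beta}\|_{p_1}^{p_1}.
\]
Integration against $\beta^{p-1}d\beta$ proves \eqref{e.jump}.

\subsection*{The theorem on $\R$}
Let $f\in C_c(\R)$. Apply the discrete theorem to $n\mapsto f(y_0+\epsilon n)$, with the sequence $\mathbf t/\epsilon$, and integrate the $p$th powers over $0\le y_0<\epsilon$. As $\cW$ is affine invariant, we obtain \eqref{e.osc}--\eqref{e.var} in $L^p(\R)$ with the increments replaced by the Riemann sums $\sum_{t<|\epsilon n|\le t'}(wf)(x+\epsilon n)/n$. These converge as $\epsilon\to0$. The quantities inside the norms are lower semicontinuous under pointwise convergence of increments, so Fatou's lemma gives the theorem for $f$. The same argument passes from $C_c$ to $L^p$.

\subsection*{Proof of Corollary~\ref{c.ww}}
Every $X$ is finitely covered by one of the countably many models described in the next section, and we may take $1/\alpha$ to be an integer. So it suffices to treat one $\cW$. For flows, apply Calder\'on's transference principle \cite{Cal} to \eqref{e.var}.

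For a transformation, take $\cN=V^3$, and let $\cC f(\omega)$ be the value of $\cC$ at $0$ for the sequence $f(T^n\omega)$. Let $f^*$ be the ergodic maximal function. Apply Proposition~\ref{p.local} along orbits, integrate in $\omega$, and let $S\to\infty$. For $|f|\le M$ this gives
\[
\mu\{\cC f>C(\log M)(f^*+M^{-1})\}\le M^{-1}.
\]
In particular $\cC f$ is finite almost everywhere when $f$ is bounded.

For $f$ as in the corollary, put $M_k=2^{2^k}$ and $f_k=f\one_{M_{k-1}<|f|\le M_k}$, $k\ge1$. By Borel--Cantelli, almost everywhere $\cC f_k\lesssim2^k(f_k^*+M_k^{-1})$ for all large $k$. As in \cite{SW,Ant}, the weak $(1,1)$ inequality gives
\[
\int\min(1,2^kf_k^*)\,d\mu\le k^{-2}+C2^k\|f_k\|_1\log(k+1),
\]
which is summable by hypothesis. So $\sum_k2^kf_k^*$, and with it $\cC f$, is finite almost everywhere. Finite variation implies convergence.\qed

\section{Decomposition and Main Proposition}

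The induction to come changes the nilmanifold, so we need explicit coordinates. A \emph{model} of degree $d$, dimension $D$ and height at most $M$ is a Lie algebra $\g=\R^D$ with a filtration
\[
\g=\g_0=\g_1\supset\dots\supset\g_{d+1}=0,\qquad[\g_i,\g_j]\subset\g_{i+j},
\]
subject to two conditions. Each $\g_j$ is spanned by a final segment of the standard basis. The Baker--Campbell--Hausdorff product $yz=y+z+\frac12[y,z]+\cdots$ is a polynomial map with integer coefficients of size at most $M$.

With this product $\g$ is a group, $\g_d$ is central, and $\Gamma_Q=Q\Z^D$ is a lattice for each integer $Q\ge1$. We give $\g$ and its quotients $\g/\Gamma_Q$ the right invariant Riemannian metric that is Euclidean at $0$. Functions on $X=\g/\Z^D$ are regarded as invariant functions on $\g$. The \emph{Lipschitz norm} is the sup norm plus the Lipschitz constant. The polynomials $\sum_jn^ja_j$ with $a_j\in\g_j$ form a group $\poly(\g)$ under pointwise multiplication.

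For the nilmanifold of Theorem~\ref{t.main}, choose a rational basis of $\log G$ adapted to the filtration, and multiply it by a suitable integer. This gives a model with $\Z^D\subset\log\Gamma$. Lifting $F$ to the finite cover, we may assume that $X$ comes from a model.

Give $\C^K$ the $\ell^r$ norm, with $1<r<2$ to be chosen. A \emph{system} of complexity at most $M$ is a model of height at most $M$, together with a map $\Phi:\Z\times X\to\C^K$, $K\le M$, such that each $\Phi(n,\cdot)$ has Lipschitz norm at most $M$. For $g\in\poly(\g)$ write $\Phi_g(n)=\Phi(n,g(n))$. We compare sequences by means of
\[
[v]_J=|J|^{-1}\max\Bigl\{\Bigl|\sum_{n\in L}v(n)\Bigr|:\ L\subset3J\text{ an interval}\Bigr\}.
\]

The main proposition says that each $\Phi_g$ can be followed, through nearly all scales, by a bounded number of sequences from a list of polynomial size.

\begin{proposition}\label{p.main}
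Let $(\g,\Phi)$ be a system of complexity at most $M$, $M\ge2$, and let $I_0$ be a dyadic interval of length $2^S$. There are a set $E\subset I_0$ and a collection $\cU$ of pairs $(I,u)$, with $I\subset I_0$ dyadic and $u:\Z\to\C^K$, such that
\[
|E|\le|I_0|/M,\qquad\sum_{(I,u)\in\cU}|I|\le M^C|I_0|,\qquad|u(n)|\le\sup_X|\Phi(n,\cdot)| ,
\]
and the following holds. For $x\in I_0\setminus E$ and $g\in\poly(\g)$, the set $\{0,\dots,S\}$ is the disjoint union of at most $C\log M$ \emph{exceptional} scales and at most $C$ intervals $\Sigma$. For each $\Sigma$ there is $(I,u)\in\cU$ with
\[
J_s(x)\subset I,\qquad[\Phi_g-u]_{J_s(x)}\le1/M\qquad(s\in\Sigma).
\]
Here $C$ depends only on $d$ and $D$.
\end{proposition}

For $\Sigma=\{s_0,\dots,s_1\}$, let $H^\Sigma_tv(x)$ be the sum of $v(x+n)/n$ over $2^{s_0-1}<|n|\le\min(t,2^{s_1})$. For a $\C^K$-valued function $a$, let $\cN(a)$ be the supremum of $\cN(\phi(a))$ over linear functionals $\phi$ of norm at most $1$. This is at most $(\sum_i\cN(a_i)^r)^{1/r}$, so (N3) holds for our $r$, uniformly in $K$. By (N2), $\cN(H^\Sigma v)$ increases with $\Sigma$. On a single scale the $V^1$ norm is $\lesssim\cM v(x)$, and summation by parts bounds the $V^\infty$ norm by $C[v]_{J_s(x)}$. Thus
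\begin{equation}\label{e.single}
\cN(H^{\{s\}}v(x))\lesssim\bigl([v]_{J_s(x)}\,\cM v(x)\bigr)^{1/2}.
\end{equation}
For many scales we have the Tree Lemma, proved in Section~\ref{s.tree}.

\begin{lemma}\label{l.tree}
Let $I$ be dyadic, $R\ge2$, $K\le R$ and $R^{-1}\le\sigma\le1$. Let $v:\Z\to\C^K$ satisfy $|v|\le R$. There is $E\subset I$ with $|E|\le|I|/R$ and the following property. Suppose that $x\in I\setminus E$, that $\cM v(x)\le1$, and that $\Sigma$ is an interval of scales with $J_s(x)\subset I$ and $[v]_{J_s(x)}\le\sigma$ for all $s\in\Sigma$. Then
\[
\cN(H^\Sigma v(x))\le C\sigma^{1/2}\log R .
\]
\end{lemma}

\subsection*{The Deduction of Proposition~\ref{p.local}}
It suffices to prove that, outside a set of cardinality $|I_0|/M$,
\begin{equation}\label{e.normalized}
\cC_Sf(x)\le C\log M\qquad\text{whenever }\cM f(x)\le1 .
\end{equation}
Indeed, we may then apply this to $2^{-j}f$ for all $j$ with $M^{-1}\le2^j\le2M$, with $M^3$ in place of $M$. We may also assume that $M$ exceeds the height of our fixed model.

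\smallskip
\emph{Step 1.} Let $\Psi:X\to\C^K$, $K\le M$, have $|\Psi|\le1$ and Lipschitz constant at most $M$. Put $\Phi(n,y)=f(n)\Psi(y)$. We prove \eqref{e.normalized} with $\sup_g\cN(H^{\{0,\dots,S\}}\Phi_g)$ in place of $\cC_Sf$, by chaining.

For $k\ge1$, Proposition~\ref{p.main} with parameter $M_k=2^{k+3}M^2$ gives $E_k$ and $\cU_k$. Put $\cU_0=\{(I_0,0)\}$. Add to $E_k$ the points lying in more than $M_k^{C+1}$ intervals of $\cU_k$, counted with multiplicity, and discard the pairs with $I\subset E_k$. Now $|E_k|\le2|I_0|/M_k$. Since dyadic intervals are nested, no point lies in more than $M_k^{C+1}$ of the remaining intervals. Therefore, for $k\ge0$,
\[
\sum_{(I,u)\in\cU_k}\ \sum_{(I',u')\in\cU_{k+1}}|I\cap I'|\le M_{k+1}^C|I_0| .
\]
For each nonzero term apply Lemma~\ref{l.tree} on $I\cap I'$, with $v=(u'-u)/4$, $\sigma=2^{-k}$ and $R=M_{k+1}^{C+1}$. Add its exceptional set to $E_{k+1}$. The union of all the $E_k$ has cardinality at most $|I_0|/M$.

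Fix $g$, and fix $x$ outside this union with $\cM f(x)\le1$. Put $u_{0,s}=0$. For $k\ge1$ let $u_{k,s}$ be the sequence that Proposition~\ref{p.main} assigns to the scale $s$ at level $k$. If $s$ is exceptional at that level, let $u_{k,s}=\Phi_g$. Then
\[
|u_{k,s}|\le|f|,\qquad[\Phi_g-u_{k,s}]_{J_s(x)}\le3\cdot2^{-k}.
\]
In particular $u_{k,s}\to\Phi_g$ on $3J_s(x)$, and
\[
H^{\{0,\dots,S\}}\Phi_g(x)=\sum_{k\ge0}\ \sum_{s=0}^SH^{\{s\}}(u_{k+1,s}-u_{k,s})(x).
\]
Fix $k$. Each of the $O(\log M_{k+1})$ scales that are exceptional at level $k$ or $k+1$ contributes $O(2^{-k/2})$ to $\cN$, by \eqref{e.single}. The other scales form $O(1)$ intervals, on each of which the difference is one of the sequences $u'-u$ above. Each such interval contributes $O(2^{-k/2}\log M_{k+1})$, by Lemma~\ref{l.tree}. The sum over $k$ is $O(\log M)$.

\smallskip
\emph{Step 2.} For $j\ge1$ take a partition of unity $(\varphi_{j,i})_i$ on $X$ whose supports have diameter at most $2^{-j}$. We can arrange that the number of functions and their Lipschitz constants are $O(2^{Cj})$. For $j=0$ take the single function $1$. Choose points $y_{j,i}$ in the supports, and put $\Pi_jF=\sum_iF(y_{j,i})\varphi_{j,i}$. Then
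\[
\Pi_jF-\Pi_{j-1}F=\sum_{i,i'}\bigl(F(y_{j,i})-F(y_{j-1,i'})\bigr)\varphi_{j,i}\varphi_{j-1,i'} .
\]
Let $\Psi_j$ be the vector of those products $\varphi_{j,i}\varphi_{j-1,i'}$ that do not vanish identically, and let $\Psi_0=1$. Then $|\Psi_j|\le1$, and $\Psi_j$ has $K_j\lesssim2^{Cj}$ components. If $\|F\|_{C^\alpha}\le1$, we have $F=\sum_j\phi_j(\Psi_j)$ uniformly, with functionals of norm
\[
\|\phi_j\|\lesssim2^{-j\alpha}K_j^{1/r'}\lesssim2^{-j\alpha/2},
\]
provided $r$ is close enough to $1$. The $\Psi_j$ do not depend on $F$. Apply Step 1 to $\Psi_j$ with parameter $(2^{j+1}M)^C$. Summing over $j$ gives \eqref{e.normalized}.\qed

\section{Main Lemmas}

This section proves Proposition~\ref{p.main}. Throughout, $M\ge2$, and $C$ depends only on the degree and the dimension. The first lemma is the greedy argument of the weak regularity lemma \cite{FK}, run down the dyadic tree. Write $\langle f,w\rangle_I=|I|^{-1}\sum_If\overline w$.

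\begin{lemma}[Selection Lemma]\label{l.select}
Let $\mathcal V$ be a set of sequences bounded by $1$, let $I_0$ be dyadic, let $f:I_0\to\C$, and let $\tau>0$. There is a finite list of pairs $(I_T,w_T)$, with $I_T\subset I_0$ dyadic and $w_T\in\mathcal V$, such that $\sum_T|I_T|\le\tau^{-2}\|f\|_2^2$ and the following holds. If $I\subset I_0$ is dyadic, $w\in\mathcal V$ and $|\langle f,w\rangle_I|>2\tau$, then
\[
\sum_{T:\,I_T\supset I}|\langle w_T,w\rangle_I|>1 .
\]
\end{lemma}

\begin{proof}
Start with the remainder $\tilde f=f$, and visit the dyadic intervals in order of decreasing length. As long as some $w\in\mathcal V$ has $|\langle\tilde f,w\rangle_I|>\tau$, add $(I,w)$ to the list and subtract $\tau cw\one_I$ from $\tilde f$, where $c$ is the phase of $\langle\tilde f,w\rangle_I$. This lowers $\|\tilde f\|_2^2$ by at least $\tau^2|I|$, which proves the first claim. When we leave $I$, the remainder on $I$ is $f-\tau\sum_{I_T\supset I}c_Tw_T$. Its inner product with each $w\in\mathcal V$ has modulus at most $\tau$. The second claim follows.
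\end{proof}

We record five elementary facts about a model of height at most $M$.
\begin{enumerate}
\item[(G1)] The $i$th coordinate of $yz-y-z$ depends only on earlier coordinates. Hence the standard basis is a Mal'cev basis for $\Z^D$, and every coset of $\Gamma_Q$ meets $[0,Q]^D$.

\item[(G2)] We have $\dist(uy,y)\le|u|$. If $\dist(y',y)\le M^{-C}$, then $y'=uy$ with $|u|\le M^C\dist(y',y)$. Also $|aua^{-1}|\le(M+|a|)^C|u|$, and $\dist(y,y')\le(M+|y|+|y'|)^C|y-y'|$.

\item[(G3)] For $0<\delta<1$ there is a partition of unity on $X$ by at most $(M/\delta)^C$ nonnegative functions, with supports of diameter at most $\delta$ and Lipschitz constants at most $(M/\delta)^C$. This follows from (G1) and (G2).

\item[(G4)] If $c\in Q^{-1}\Z^D$ and $\lambda\in Q^dQ_1\Z^D$, then $c^{-1}\lambda c$ and $c^{-1}(c+\lambda)$ lie in $\Gamma_{Q_1}$. Indeed, both are integer polynomials in $(c,\lambda)$ of degree at most $d$ that vanish at $\lambda=0$.

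\item[(G5)] Let $\h\subset\g$ be a subalgebra and $W\subset\h\cap\g_d$ a subspace, both spanned by integer vectors of size at most $M$, and let $Q\le M$. Filter $\h/W$ by the images of the $\h\cap\g_j$. There are vectors in $\h\cap Q\Z^D$ of size at most $M^C$ whose images form a basis making $\h/W$ a model of height at most $M^C$. To see this, choose an adapted basis by Cramer's rule. Multiplying it by an integer $m$ multiplies the terms of degree $j$ in the group law by $m^{j-1}$, so a suitable $m\le M^C$ clears all denominators.
\end{enumerate}

In these coordinates, \cite[Theorem 2.9]{GT} gives the following.

\begin{GT}
Let $\g$ be a model of height at most $M$, and let $\Theta$ be a function on $X$ with integral zero and Lipschitz norm at most $M$. Let $g\in\poly(\g)$ satisfy $|\sum_{m=1}^N\Theta(g(m))|\ge N/M$. Then there is a nonzero linear form $\eta$ on $\g$, vanishing on $[\g,\g]$ and with integer coefficients of size at most $M^C$, such that
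\[
\eta(g(m))=\sum_{j=0}^d\alpha_j\binom mj,\qquad\dist(\alpha_j,\Z)\le M^CN^{-j}.
\]
\end{GT}

Given $x\in\Z$ and $N\ge1$, call $\varepsilon\in\poly(\g)$ \emph{$M$-smooth} if its coefficient of $(n-x)^j$ has size at most $MN^{-j}$, for every $j\ge0$. Call $\gamma\in\poly(\g)$ \emph{$M$-rational} if its coefficients have a common denominator at most $M$. Both classes are closed under products, with $M^C$ in place of $M$. The next lemma is a variant of the factorization theorem of \cite{GT}, with a similar proof.

\begin{lemma}[Factorization Lemma]\label{l.factor}
Let $\g$ be a model of height at most $M$, and let $Z\subset\g_d$ be a nonzero rational subspace. Let $\Theta$ be a function on $X$ of Lipschitz norm at most $M$, with average zero on every orbit of $Z$. Suppose that $g\in\poly(\g)$ and
\[
\Bigl|\sum_{n\in P}\Theta(g(n))\Bigr|\ge N/M
\]
for an arithmetic progression $P\subset[x-N,x+N]$. Then $g=\varepsilon g'\gamma$ in $\poly(\g)$, where $\varepsilon$ is $M^C$-smooth, $\gamma$ is $M^C$-rational, and $g'$ takes values in a subalgebra $\h$. This subalgebra is spanned by integer vectors of size at most $M^C$, and $Z\not\subset\h$.
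\end{lemma}

\begin{proof}
We may take $x=0$, and we induct on the dimension. Write $P=\{n_0+qm:1\le m\le N'\}$. Then $N/M^2\le N'\le3N$, and we may take $1\le q\le4M^2$. Since $\Theta$ has integral zero, the Green--Tao Theorem applies to $g(n_0+qm)$. It gives a form $\eta$ with
\[
\eta(g(n_0+qm))=\sum_{j=0}^{j_0}(k_j+\beta_j)\binom mj,\qquad k_j\in\Z,\quad|\beta_j|\le M^CN^{-j}.
\]
Here $j_0$ is the largest index with $\eta(\g_{j_0})\ne0$; the left side has degree at most $j_0$. Substitute $m=(n-n_0)/q$ in this polynomial identity. We get $\eta(g(n))=R_1(n)+R_2(n)$, where both polynomials have degree at most $j_0$. The coefficient of $n^j$ in $R_1$ is at most $M^CN^{-j}$ in size, and the coefficients of $R_2$ have denominator $d!\,q^d$.

Choose a standard basis vector $e\in\g_{j_0}$ with $\eta(e)\neq0$, and put
\[
\varepsilon=R_1e/\eta(e),\qquad\gamma=R_2e/\eta(e),\qquad g'=\varepsilon^{-1}g\gamma^{-1}.
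\]
As $\eta$ is a group homomorphism, $g'$ takes values in $\h=\ker\eta$. If $Z\not\subset\h$, we are done.

Suppose that $Z\subset\h$. Let $Q\le M^C$ be a common denominator for $\gamma$. By (G4), the coset $\gamma(n)\Z^D$ has period $Q^{d+1}$. Split $P$ by residue classes modulo $Q^{d+1}$, and by intervals of length $M^{-C}N$. This gives at most $M^C$ progressions. On each of them there are constants $a$ and $c$, with $|a|\le M^C$ and $c\in Q^{-1}\Z^D$, such that
\[
|\Theta(g(n))-\Theta(ag'(n)c)|\le1/(6M).
\]
So on one of these progressions, the function $\Theta'(y)=\Theta(ayc)$ satisfies $|\sum\Theta'(g'(n))|\ge M^{-C}N$.

By (G5), make $\h$ a model whose lattice lies in $Q^d\Z^D$. By (G4), $\Theta'$ is invariant under that lattice. By (G2), it has Lipschitz norm at most $M^C$. It has average zero on the orbits of $Z$, because $Z$ is central. The inductive hypothesis gives $g'=\varepsilon'g''\gamma'$, and $g=(\varepsilon\varepsilon')g''(\gamma'\gamma)$ is the required factorization.
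\end{proof}

Say that $g,h\in\poly(\g)$ are \emph{$M$-linked} at $(x,N)$ if
\[
\Bigl|\sum_{n\in L}\psi(g(n))\psi(h(n))\Bigr|\ge N/M
\]
for some interval $L\subset[x-N,x+N]$ and some real function $\psi$ on $X$, of Lipschitz norm at most $M$ and with average zero on the orbits of $\g_d$. Once $h$ is known, a sequence linked to it has fewer degrees of freedom in the top degree. The next lemma makes this precise.

\begin{lemma}[Reduction Lemma]\label{l.reduce}
Let $(\g,\Phi)$ be a system of complexity at most $M$, with $\dim\g_d=k\ge1$, and let $h\in\poly(\g)$. There is a list of at most $M^C$ systems $(\g',\Phi')$, of degree $d$ and complexity at most $M^C$, with
\[
\dim\g'\le2D,\qquad\dim\g'_d<k,\qquad\sup|\Phi'(n,\cdot)|\le\sup|\Phi(n,\cdot)|,
\]
and with the following property. If $g$ and $h$ are $M$-linked at $(x,N)$, there are a system in the list and $g'\in\poly(\g')$ such that
\[
|\Phi_g(n)-\Phi'_{g'}(n)|\le1/M\qquad\text{for }|n-x|\le M^{-C}N .
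\]
\end{lemma}

\begin{proof}
The product $\g\times\g$ is a model after its coordinates are permuted. We write its elements as $y=(y_1,y_2)$. Suppose that $g$ and $h$ are linked. Apply Lemma~\ref{l.factor} with $\Theta(y)=\psi(y_1)\psi(y_2)$ and $Z=\g_d\times0$. We obtain $(g,h)=\varepsilon\kappa\gamma$, where $\kappa$ takes values in a subalgebra $\h$ not containing $Z$. Let $Q\le M^C$ be a common denominator for $\gamma$.

\smallskip
\emph{The new model.} Let $W$ be a complement of $Z\cap\h$ in $\h\cap(\g_d\times\g_d)$, spanned by integer vectors of size at most $M^C$. The second projection is injective on $W$. So there is a linear map $A:\R^D\to\g_d$ with
\[
z_1=Az_2\qquad(z\in W),
\]
whose entries are rational, of size at most $M^C$, and with a common denominator $Q_1\le M^C$. By (G5), make $\g'=\h/W$ a model using vectors from $Q^dQ_1\Z^{2D}$. Let $\pi:\h\to\g'$ be the quotient map, and let $X'$ be the nilmanifold of $\g'$. Then $\dim\g_d'=\dim(Z\cap\h)<k$. We make these choices depend only on $\h$ and $Q$.

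\smallskip
\emph{The data.} Let $\delta=M^{-C_1}$, with $C_1$ large. Until $\Phi'$ is defined, no constant $C$ depends on $C_1$. The \emph{data} of the factorization are $\h$, $Q$, the coefficients of $\gamma$ modulo $Q^dQ_1$, and a point $a\in\delta\Z^{2D}$ nearest to $\varepsilon(x)$. There are at most $(M/\delta)^C$ possible data, over all $g$, $x$ and $N$. We construct $\Phi'$ from the data and $h$ alone.

Fix a polynomial $c(n)$ whose coefficients lie in the given residue classes. By (G4), $c(n)\Gamma_{Q_1}=\gamma(n)\Gamma_{Q_1}$. For $y\in\h$ put $p_n(y)=ayc(n)$. By the smoothness of $\varepsilon$, there is a constant $C_2$ such that
\begin{equation}\label{e.close}
\dist\bigl(p_n(\kappa(n))\Gamma_{Q_1},\,(g(n),h(n))\Gamma_{Q_1}\bigr)\le M^{C_2}\delta\qquad(|n-x|\le\delta N).
\end{equation}
For $n\in\Z$, let $Y_n$ be the set of $y\in\h$ for which $p_n(y)_2$ is within $M^{C_2}\delta$ of $h(n)$ in $\g/\Gamma_{Q_1}$.

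\smallskip
\emph{Claim.} If $y,y'\in Y_n$, and $\pi y$ and $\pi y'$ are within $\delta$ in $X'$, then $p_n(y)_1$ and $p_n(y')_1$ are within $M^C\delta$ in $X$.

By (G2) and the choice of basis for $\g'$, we have $y'=uzy\lambda$, where $|u|\le M^C\delta$, $z\in W$ and $\lambda\in Q^dQ_1\Z^{2D}$. Since $z$ is central,
\[
p_n(y')=(aua^{-1})\,z\,p_n(y)\,\bigl(c(n)^{-1}\lambda c(n)\bigr).
\]
By (G2) and (G4), $p_n(y')$ is within $M^C\delta$ of $zp_n(y)$ modulo $\Gamma_{Q_1}$.

Consider second components, and let $b\in[0,Q_1]^D$ represent the coset of $p_n(y)_2$. Since $y,y'\in Y_n$, the cosets $z_2b\Gamma_{Q_1}$ and $b\Gamma_{Q_1}$ are within $M^C\delta$. So $z_2b=u'b\lambda'$, with $|u'|\le M^C\delta$ and $\lambda'\in Q_1\Z^D$. Hence
\[
\lambda'=(b^{-1}u'^{-1}b)\,z_2=z_2+O(M^C\delta).
\]
Therefore $z_1=Az_2=A\lambda'+O(M^C\delta)$, and $A\lambda'\in\Z^D\cap\g_d$. So $z_1$ moves each point of $X$ by $O(M^C\delta)$. This proves the claim.

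\smallskip
\emph{The new function.} Take a partition of unity $(\varphi_i)$ on $X'$ as in (G3). For each $n$ and $i$ choose, if possible, a point $y_{n,i}\in Y_n$ whose image lies in the support of $\varphi_i$. Omitting the terms for which this is impossible, put
\[
\Phi'(n,\cdot)=\sum_i\Phi\bigl(n,p_n(y_{n,i})_1\bigr)\,\varphi_i .
\]
This system has complexity at most $(M/\delta)^C$ and obeys the stated sup bound. Put $g'=\pi\kappa$, and let $|n-x|\le\delta N$. By \eqref{e.close}, $\kappa(n)\in Y_n$. So if $\varphi_i(g'(n))\ne0$, then $y_{n,i}$ exists. By the claim and \eqref{e.close}, $p_n(y_{n,i})_1$ is then within $M^C\delta$ of $g(n)$ in $X$. Hence $|\Phi_g(n)-\Phi'_{g'}(n)|\le M^C\delta$, with $C$ independent of $C_1$. This is at most $1/M$ when $C_1$ is large.
\end{proof}

\subsection*{Proof of Proposition~\ref{p.main}}
We induct on $d$, and for fixed $d$ on $k=\dim\g_d$. At each stage the proposition is proved for all $D$. If $d=0$, then $X$ is a point and we take $\cU=\{(I_0,\Phi)\}$. If $k=0$, the model has degree $d-1$. So let $d,k\ge1$.

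A bar will denote averaging over the orbits of $\g_d$. Thus $\bar\Phi$ defines a system of degree $d-1$ on $\g/\g_d$. Call a dyadic interval $J\subset I_0$ \emph{active for $g$} if
\[
[\Phi_g-\bar\Phi_g]_J>1/(2M).
\]

\smallskip
\emph{Selecting tops.} By (G3) there are a partition of unity $(\varphi_i)$ and points $y_i$, at most $M^C$ in number, such that
\[
\Bigl|\Phi(n,y)-\sum_i\Phi(n,y_i)\varphi_i(y)\Bigr|\le1/(100M)
\]
for all $n$ and $y$. Put $\psi_i=\varphi_i-\bar\varphi_i$. This function is bounded by $1$ and has Lipschitz norm at most $M^C$. Averaging the last inequality shows that $\Phi-\bar\Phi$ is within $1/(50M)$ of $\sum_i\Phi(n,y_i)\psi_i$.

Hence, for a suitable $\tau=M^{-C}$, the following holds whenever $J$ is active for $g$. There are an index $i$, a coordinate $f$ of the sequence $\Phi(\cdot,y_i)$, an interval $L$, and a dyadic interval $J'\subset3J$ of length $|J|$, such that
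\begin{equation}\label{e.active}
|\langle f,\one_L\,\psi_i\circ g\rangle_{J'}|>2\tau .
\end{equation}

For each $i$ and each coordinate $f$, apply Lemma~\ref{l.select} on each of the three dyadic intervals that make up $3I_0$. Take for $\mathcal V$ the set of sequences $\one_L\,\psi_i\circ h$, with $L$ an interval and $h\in\poly(\g)$. Altogether we obtain \emph{tops} $(I_T,h_T)$ with $\sum_T|I_T|\le M^C|I_0|$. For a suitable $C_3$, the set
\[
E_0=\Bigl\{x\in I_0:\sum_T\one_{3I_T}(x)>M^{C_3}\Bigr\}
\]
has cardinality at most $|I_0|/(3M)$.

Suppose that $J$ is active for $g$, and let $x\in J\setminus E_0$. Every top with $I_T\supset J'$ has $x\in3I_T$, so there are at most $M^{C_3}$ such tops. By \eqref{e.active} and Lemma~\ref{l.select}, one of them has an inner product of size at least $M^{-C_3}$ with $\one_L\,\psi_i\circ g$ on $J'$. Thus, for a suitable $M_1=M^C\ge6M$, there is a top such that
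\begin{equation}\label{e.linked}
x\in3I_T,\qquad|I_T|\ge|J|,\qquad\text{$g$ and $h_T$ are $M_1$-linked at $(x,2|J|)$.}
\end{equation}

\smallskip
\emph{The list.} For each top, Lemma~\ref{l.reduce} with parameter $M_1$ gives at most $M^C$ systems. Apply the inductive hypothesis to each of them, on each dyadic interval $I\subset3I_T\cap I_0$ of length $|I_T|$. Apply it also to $\bar\Phi$ on $I_0$. The intervals in these applications have total length at most $M^C|I_0|$. So we can use one parameter $M_2=M^C\ge2M$ in all of them, so large that the exceptional sets have total cardinality at most $|I_0|/(2M)$. Let $E$ be the union of these sets and $E_0$, and let $\cU$ be the union of all the collections obtained. The three bounds in the proposition hold.

\smallskip
\emph{Splitting the scales.} Fix $x\in I_0\setminus E$ and $g$. Let $s^*$ be the largest $s\le S$ such that $J_s(x)$ is active for $g$, or $-1$ if there is none. For $s>s^*$ we have $[\Phi_g-\bar\Phi_g]_{J_s(x)}\le1/(2M)$. On these scales we use the decomposition for $\bar\Phi$ and the projection of $g$.

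If $s^*\ge0$, take a top as in \eqref{e.linked} for $J=J_{s^*}(x)$. Lemma~\ref{l.reduce} gives $\Phi'$ and $g'$ such that
\[
[\Phi_g-\Phi'_{g'}]_{J_s(x)}\le3/M_1\le1/(2M)\qquad(0\le s\le s^*-C\log M).
\]
On these scales we use the decomposition for $\Phi'$ and $g'$, on the interval $I\ni x$ of length $|I_T|\ge2^{s^*}$. The $O(\log M)$ scales in between are declared exceptional. In both ranges the total error is at most $1/(2M)+1/M_2\le1/M$. We have used $O(1)$ intervals of scales and $O(\log M)$ exceptional scales. This closes the induction.\qed

\section{Proof of Lemma~\ref{l.tree}}\label{s.tree}

We arrange the relevant intervals in trees, count the trees, and prove an exponential estimate on each. The last step adapts the arguments of \cite{Car,Hunt}, with the partition of the line used in \cite{LaTh}.

\subsection*{The trees}
Consider the dyadic intervals $J\subset I$ that contain a point where $\cM v\le1$, in order of decreasing length. If the parent of $J$ belongs to a tree and $[v]_J\le8\sigma$, put $J$ in that tree. Otherwise, if $[v]_J\le\sigma$, make $J$ the top of a new tree. Otherwise leave $J$ out. For $x$ and $\Sigma$ as in the lemma, all the intervals $J_s(x)$, $s\in\Sigma$, lie in one tree. We claim that
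\begin{equation}\label{e.count}
\sum_{\text{tops }J_0}|J_0|\lesssim R^7|I| .
\end{equation}

Fix $y\in I$. Let $A^+_m$ and $A^-_m$ be the averages of $v\one_{3I}$ over $[y,y+m)$ and $[y-m,y)$. Let $J''\subsetneq J$ be consecutive tops containing $y$. By construction there is an interval $J'$ strictly between them with $[v]_{J'}>8\sigma$. A sum over an interval in $3J'$ is a sum or difference of two of the quantities $mA_m^\pm$, with $m\le2|J'|$. So for some sign and some $m\le2|J'|\le|J|$ we have $m|A_m^\pm|>4\sigma|J'|$, and in particular $|A^\pm_m|>2\sigma$.

On the other hand, $[v]_{J''}\le\sigma$. This forces $m>|J''|$, and it gives $|A^\pm_{|J''|}|\le\sigma$. So some coordinate of $A^\pm$ jumps by more than $\sigma/K$ between the lengths $|J''|$ and $|J|$. These ranges do not overlap for different pairs of consecutive tops. Sum over $y$, and apply the jump inequality for averages to each coordinate. The left side of \eqref{e.count} is then at most $|I|+CK(K/\sigma)^2R^2|I|$, which proves the claim.

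\subsection*{One tree}
Let $\mathcal S$ be a tree with top $J_0$, of length $2^{s_1}$. For $x\in J_0$, the scales $s$ with $J_s(x)\in\mathcal S$ form an interval $\Sigma(x)=\{s_0(x),\dots,s_1\}$. Put $Y(x)=\cN(H^{\Sigma(x)}v(x))$. We shall show that
\begin{equation}\label{e.onetree}
\|Y\|_{\ell^p(J_0)}\le Cp\,\sigma^{1/2}|J_0|^{1/p},\qquad2\le p<\infty .
\end{equation}
By Chebyshev's inequality, $Y\le eCp\sigma^{1/2}$ outside a set of cardinality $e^{-p}|J_0|$. Taking $p$ to be a large multiple of $\log R$, and using \eqref{e.count} and (N2), we obtain the lemma.

Partition $3J_0$ into the maximal dyadic intervals $L$ such that either $L$ is a single point or $3L$ contains no member of $\mathcal S$. For each $L$ there is $J\in\mathcal S$ with $L\subset3J$ and $|J|\le4|L|$. This is clear if $|J_0|=1$. Otherwise the parent $\hat L$ lies in $3J_0$, and $3\hat L$ contains a member of $\mathcal S$. Passing to an ancestor if necessary, we may take that member to have length $|\hat L|$ or $2|\hat L|$, as required.

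Every $J\in\mathcal S$ has $[v]_J\le8\sigma$ and contains a point where $\cM v\le1$. Therefore
\begin{equation}\label{e.leaf}
\sum_L|v|\lesssim|L|,\qquad\Bigl|\sum_{L'}v\Bigr|\lesssim\sigma|L|\quad\text{for all intervals }L'\subset L .
\end{equation}
Write $v\one_{3J_0}=\tilde v+b$, where $\tilde v$ equals the average of $v$ on each $L$. Then $|\tilde v|\lesssim\sigma$. The function $b$ also satisfies \eqref{e.leaf}, has sum zero on each $L$, and vanishes on the single points.

The contribution of $\tilde v$ to $Y$ is at most $\tilde Y=\cN(H\tilde v)$. For any dyadic $J$, apply (N3) to $\tilde v\one_{3J}$, and Lemma~\ref{l.reg} to the rest of $\tilde v$. This shows that $\tilde Y$ has dyadic BMO norm $O(\sigma)$. By (N3), its average over $J_0$ is also $O(\sigma)$. The John--Nirenberg inequality gives $\|\tilde Y\|_{\ell^p(J_0)}\lesssim p\sigma|J_0|^{1/p}$.

For the contribution of $b$, fix $x\in J_0$ and a functional $\phi$ of norm at most $1$. By symmetry it suffices to treat the terms of $H^{\Sigma(x)}\phi(b)(x)$ with $n>0$. Put
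\[
\theta_L(x)=\frac{|L|}{|L|+\dist(x,L)},\qquad\Delta(x)=\sum_L\theta_L(x)^2,
\]
and let $L^+=L\cap(x+2^{s_0(x)-1},x+2^{s_1}]$.

Let $L$ have more than one point, and let $y\in L^+$. Then $y-x\ge|L|$. This is clear if $x\notin3L$. If $x\in3L$, then $|L|\le2^{s_0(x)-1}$, since otherwise $3L$ would contain $J_{s_0(x)}(x)\in\mathcal S$. It follows that $1/(y-x)\le2\theta_L/|L|$ on $L^+$.

Now use \eqref{e.leaf} and summation by parts. While $x+t$ runs through $L^+$, our function of $t$ has $V^1$ norm $O(\theta_L)$ and $V^\infty$ norm $O(\sigma\theta_L)$. So its $V^2$ norm there is $O(\sigma^{1/2}\theta_L)$. If $L^+=L$, its net increment is $O(\sigma\theta_L^2)$, because $b$ has sum zero on $L$. There are at most two other nonempty $L^+$, and each has net increment $O(\sigma)$. Split every increment at the ends of the intervals $L^+$. The full $V^2$ norm is then
\[
\lesssim\sigma(1+\Delta(x))+(\sigma\Delta(x))^{1/2}\lesssim\sigma^{1/2}(1+\Delta(x)),
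\]
uniformly in $\phi$.

Finally, for $u\ge0$ we have $\sum_x\theta_L(x)^2u(x)\lesssim|L|\min_L\cM u$. Hence
\[
\sum_x\Delta(x)u(x)\lesssim\sum_{3J_0}\cM u\lesssim p\,|J_0|^{1/p}\|u\|_{p'} .
\]
By duality, $\|\Delta\|_p\lesssim p|J_0|^{1/p}$. This proves \eqref{e.onetree}.\qed

\section{Concluding Remarks}

Some smoothness of $F$ is necessary in Corollary~\ref{c.ww}, even for $f=1$. For irrational $\theta$, the functional $F\mapsto\sum_{0<|n|\le N}F(n\theta)/n$ on $C(\R/\Z)$ has norm $2\sum_{n\le N}1/n$. By the Banach--Steinhaus theorem, the series diverges for some continuous $F$.

Theorem~\ref{t.main} contains the Carleson--Hunt inequality, so by Kolmogorov's example it has no weak type analogue at $p=1$. The class in Corollary~\ref{c.ww} is the one in which Antonov \cite{Ant} proved convergence of Fourier series, and we do not claim that it is optimal. Convergence of Fourier series in $L\log L$ has recently been announced in \cite{OAI}. This suggests the following.

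\begin{conjecture}
Corollary~\ref{c.ww} holds for every $f\in L\log L(\mu)$.
\end{conjecture}

We have not proved this. The triple logarithm enters only when the bounds $2^kf_k^*$ from Proposition~\ref{p.local} are added. To remove it, one would have to share the factor $\log M$ in that proposition among the different levels of the maximal function.

\end{document}
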